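\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
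\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Cs}{$C^*$-al\-ge\-bra}
\newcommand{\sh}{$^*$-ho\-mo\-mor\-phism}

\begin{document}

\title{Simple infinite $C^*$-algebras that are not $K_1$-injective,\\ and $C(X)$-algebras with simple fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that every unital Kirchberg algebra is isomorphic to $A\otimes\cO_\infty$ for some simple, separable, nuclear, properly infinite unital \Cs{} $A$ that is not $K_1$-injective. We also determine how badly proper infiniteness can fail to pass from the fibres to a unital $C(X)$-algebra. If $X$ is a compact metrizable space of finite dimension $d\ge1$, then the $(d+1)\times(d+1)$ matrices over such an algebra are properly infinite. The $d\times d$ matrices need not be, even for a nuclear continuous field with simple fibres.
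\end{abstract}

\section{Introduction}

A unital \Cs{} $A$ is $K_1$-injective if the natural map $\cU(A)/\cU^0(A)\to K_1(A)$ is injective. Blanchard, Rohde and R\o rdam proved in \cite[Theorem 5.5]{BRR} that several assertions stand or fall together. Among them are that all unital properly infinite \Cs s are $K_1$-injective, that proper infiniteness passes from the fibres to a unital $C(X)$-algebra, that it passes to pull-backs along surjections, and that the full unital free product $\cO_\infty*\cO_\infty$ is $K_1$-injective. The first of these became Problem LXI in \cite{STW}. The present paper concerns how far the assertions are from being true.

That they are false was shown very recently by Ravnanger, R\o rdam and Toyota, \cite{RRT}. They apply a fixed point theorem to the GNS module over the state space of $\cO_2$, and they obtain a nuclear, non-simple, properly infinite \Cs{} that is not $K_1$-injective. Shortly before, Toms, \cite{Toms}, had constructed a simple AH-algebra that is not $K_1$-injective; this algebra is stably finite. On the positive side, purely infinite simple \Cs s are $K_1$-injective by a theorem of Cuntz, \cite{Cu}. A simple infinite \Cs{} is properly infinite, but need not be purely infinite, \cite{Ror}, so these results leave the simple infinite case open.

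We show that $K_1$-injectivity fails for simple, separable, nuclear, infinite \Cs s, and that no condition on $K$-theory or $KK$-theory restores it. For \emph{every} unital Kirchberg algebra $Q$ there is such an algebra $A$ with $A\otimes\cO_\infty\cong Q$ for which $\cU(A)/\cU^0(A)\to K_1(A)$ has infinite kernel (Theorem~\ref{thm:main1}). It follows that the full unital free product of two separable, exact, properly infinite unital \Cs s is never $K_1$-injective (Corollary~\ref{cor:free}). This confirms, for such algebras, an expectation stated in \cite{RRT}.

Some matrix algebra over a unital $C(X)$-algebra with properly infinite fibres is always properly infinite, \cite[Theorem 2.11]{BRR}, and by \cite{RRT} matrices of size one do not suffice. We show that for every compact metrizable space $X$ of finite dimension the least size that always works is exactly $\dim X+1$ (Theorem~\ref{thm:main2}). The examples showing sharpness are nuclear continuous fields with simple fibres.

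The proofs have two parts. In Section~\ref{sec:simple} we replace certain extensions of Kirchberg algebras by simple \Cs s, without losing the obstructions we care about. This uses generalized inductive limits in the sense of Blackadar and Kirchberg, \cite{BK}, and the lifting of homotopies to approximate homomorphisms, as developed by Carri\'on and Schafhauser, \cite{CS}, and by Shulman, \cite{Sh}. In Section~\ref{sec:examples} we construct the extensions. Like the algebra in \cite{RRT}, they arise by adjoining rank one projections to a Cuntz algebra. The obstructions are Euler classes, as in the work of Villadsen, \cite{Vi}, and R\o rdam, \cite{Ror}. In the first example we use a degree argument on a ball, an idea that goes back to Dixmier and Douady, \cite{DD}. In the second we use the bordism class of a zero set, as Toms does with spin bordism; we work with framed bordism and rely on the Segal conjecture.

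\section{Matrix algebras over $C(X)$-algebras}\label{sec:CX}

We use the notation of \cite{BRR}. For a unital $C(X)$-algebra $A$ and a closed set $F\subseteq X$, the quotient of $A$ by $C_0(X\setminus F)A$ is denoted $A_F$, and $a_x$ is the image of $a$ in the fibre $A_x$. We have
\begin{equation}\label{eq:norm}
\|a_x\|=\inf\{\|ha\| : h\in C(X),\ 0\le h\le1,\ h(x)=1\}.
\end{equation}
Hence $x\mapsto\|a_x\|$ is upper semi-continuous, and isometric $C(X)$-linear maps preserve the norms in the fibres. If all these functions are continuous, $A$ is called \emph{continuous}.

A full, properly infinite projection $p\in M_r(A)$ satisfies $1_A\precsim p$. Conversely, if $1_A$ is properly infinite and $1_A\precsim p$, then $p\oplus p\precsim1_A\precsim p$, so $p$ is properly infinite.

The upper bound on the size of matrices is easy. It combines a partition of unity argument (compare \cite[Proposition 2.2]{Bl}) with a colouring of the cover.

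\begin{proposition}\label{prop:upper}
Let $X$ be a compact metrizable space of covering dimension at most $d$, and let $A$ be a unital $C(X)$-algebra with properly infinite fibres. Then $M_{d+1}(A)$ is properly infinite.
\end{proposition}

\begin{proof}
Each point has a closed neighbourhood $F$ with $A_F$ properly infinite, \cite[Lemma 2.10]{BRR}. The interiors of these sets have a finite open refinement which is the union of $d+1$ families of pairwise disjoint sets. Take a subordinate partition of unity and add up the functions within each family. This gives $h_0+\dots+h_d=1$, where the support $F_i$ of $h_i$ is such that $A_{F_i}$ is a finite direct sum of properly infinite algebras (or zero). Let $t_{i,1},\dots,t_{i,2d+2}\in A$ lift isometries in $A_{F_i}$ with orthogonal ranges. Then $h_it_{i,k}^*t_{i,l}=\delta_{kl}h_i$. So the $(d+1)\times(2d+2)$ matrix $v=(h_i^{1/2}t_{i,k})$ satisfies $v^*v=1$.
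\end{proof}

A Kirchberg algebra is a simple, separable, nuclear, purely infinite \Cs. We shall use the following results. Part (i) is from \cite{KP}. Part (ii) is a special case of \cite[Theorem B]{Ga}, which extends the uniqueness theorems of Kirchberg and Phillips. A \sh{} is \emph{full} if it maps non-zero elements to full elements.

\begin{theorem}\label{thm:KP}
\begin{enumerate}
\item Every separable, exact, unital \Cs{} embeds unitally into $\cO_2$, and $Q\cong Q\otimes\cO_\infty$ for every Kirchberg algebra $Q$.
\item Let $D\cong D\otimes\cO_\infty$ be separable, nuclear and unital, and let $B$ be unital. Two full unital \sh s $D\to B$ with the same class in $KK(D,B)$ are asymptotically unitarily equivalent.
\end{enumerate}
\end{theorem}

\section{Passing to simple fibres}\label{sec:simple}

In this section $Q$ is a unital Kirchberg algebra and $X$ is a compact metrizable space. We write ucp for unital completely positive, and $E_\infty$ for $\ell^\infty(E)/c_0(E)$. A map $\varphi$ is \emph{$\ep$-multiplicative on $F$} if $\|\varphi(ab)-\varphi(a)\varphi(b)\|\le\ep$ for all $a,b\in F$.

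\begin{definition}
Let $E$ be a separable, nuclear, unital $C(X)$-algebra that contains $C(X,Q)$ as a unital $C(X)$-subalgebra. We call $E$ \emph{admissible} if there is a \sh{} $q\colon E\to C(X,Q)$, equal to the identity on $C(X,Q)$, such that
\begin{itemize}
\item[(a)] the ideal $J=\ker q$ has no non-zero unital quotient;
\item[(b)] $q$ is homotopic, through unital $C(X)$-linear \sh s, to an injective \sh{} $\beta\colon E\to C(X,Q)$.
\end{itemize}
\end{definition}

Our admissible algebras come from the following construction. Let $D=I+Q$ be a \Cs{} in which $I$ is a separable ideal of type I and $Q$ is a unital subalgebra. Note that $I\cap Q=0$. With $Q$ embedded as the constant functions, put
$$D[d]=C_0(\T^d\setminus\{1\},I)+Q\subseteq C(\T^d,D).$$

\begin{lemma}\label{lm:admissible}
Every \Cs{} $E$ with $C(X,Q)\subseteq E\subseteq C(X,D[d])$ is admissible.
\end{lemma}

\begin{proof}
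Let $q$ be evaluation at $1\in\T^d$. Its kernel $J$ is of type I, so $E$ is nuclear. If $J$ had a non-zero unital quotient, it would have a finite dimensional irreducible representation. This would extend to $E$ and restrict to a unital finite dimensional representation of $Q$, which is impossible. So (a) holds.

It suffices to prove (b) when $X$ is a point and $E=D[d]$, since the homotopy can then be applied pointwise and restricted. Put $C=C([0,1],D)$. Let $\iota\colon Q\to C$ be the inclusion, and let $\rho\colon C\to Q$ be a \sh{} with $\rho\iota=\id_Q$. Choose a continuous surjection $c\colon[0,1]\to\T^d$ with $c(0)=1$, and define $\kappa_t\colon E\to C$ by $\kappa_t(a)(s)=a(c(st))$. Then $\kappa_0=\iota q$, and $\kappa_1$ is injective.

Take a non-unitary isometry $v\in Q$. As $[1-vv^*]=0$ in $K_0(Q)$, the corner $(1-vv^*)Q(1-vv^*)$ contains $\cO_2$ unitally. So there is a unital embedding $\chi$ of $C$ into this corner that factors through $\cO_2$. Now $\theta=v\rho(\cdot)v^*+\chi$ is a unital embedding $C\to Q$, and $[\theta\iota]=[\id_Q]$ in $KK(Q,Q)$. By Theorem~\ref{thm:KP}, $\theta\iota$ is asymptotically unitarily equivalent to $\id_Q$. After conjugating $\theta$ by a unitary we may therefore assume that $\theta\iota$ is homotopic to $\id_Q$. Thus $q$ is homotopic to $\theta\iota q=\theta\kappa_0$, and hence to $\beta=\theta\kappa_1$.
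\end{proof}

Since $q$ lifts to $\id_E$, the homotopic map $\beta$ lifts to approximate homomorphisms that are homotopic to $\id_E$; see \cite{CS,Sh} for general results of this kind. We need the following version.

\begin{lemma}\label{lm:lift}
Let $E$ be admissible. There are $C(X)$-linear ucp maps $\Phi_k^s\colon E\to E$, for $k\ge1$ and $s\in[0,1]$, point-norm continuous in $s$, such that
\begin{enumerate}
\item $\Phi^1_k=\id_E$ and $q\Phi_k^0=\beta$;
\item $\lim_{k}\sup_s\|\Phi_k^s(ab)-\Phi_k^s(a)\Phi_k^s(b)\|=0$ for all $a,b\in E$;
\item the induced \sh s $\Phi^s\colon E\to E_\infty$ are point-norm continuous in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\gamma_t)$ be a homotopy as in (b), with $\gamma_0=\beta$ and $\gamma_1=q$. Regard it as a \sh{} $\gamma$ from $E$ to $\widetilde E=C([0,1],E)$. Let $(e_k)$ be a quasi-central approximate unit for $J$ in $E$, and define $g_k\in\widetilde E$ by $g_k(s)=s+(1-s)e_k$. The element $g=(g_k)$ of $\widetilde E_\infty$ commutes with the constant copy of $E$, and $gc=c$ for $c\in J$. Hence there is a \sh{} $\mu\colon C([0,1],E)\to\widetilde E_\infty$ with $\mu(h\otimes a)=h(g)a$. It satisfies $\mu(b)c=b(1)c$ and $c\mu(b)=cb(1)$ for $c\in J$. As $\gamma_1=q$, it follows that
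$$\Phi(a)=\mu(\gamma(a))+(a-q(a))$$
defines a \sh{} $E\to\widetilde E_\infty$. Let $\Phi^s\colon E\to E_\infty$ be its evaluation at $s$. Since $s\mapsto s+(1-s)e_k$ is $1$-Lipschitz for all $k$, the maps $\Phi^s$ are point-norm continuous in $s$.

Let $h_0,\dots,h_N$ be the piecewise linear partition of unity on $[0,1]$ with $h_j(j/N)=1$. Define $C(X)$-linear ucp maps $E\to\widetilde E$ by
$$\Phi_{N,k}(a)=\sum_{j<N}h_j(g_k)^{1/2}\gamma_{j/N}(a)h_j(g_k)^{1/2}+h_N(g_k)^{1/2}a\,h_N(g_k)^{1/2}.$$
Their evaluations at $s=1$ and $s=0$ satisfy (i). For fixed $N$, the sequence $(\Phi_{N,k}(a))_k$ represents
$$\mu\Big(\sum_{j\le N}h_j\otimes\gamma_{j/N}(a)\Big)+(a-q(a)),$$
which tends to $\Phi(a)$ as $N\to\infty$. Since $E$ is separable, $(\Phi_{N(k),k})_k$ lifts $\Phi$ provided that $N(k)\to\infty$ slowly enough. Let $\Phi_k^s$ be the evaluation of $\Phi_{N(k),k}$ at $s$.
\end{proof}

\begin{theorem}\label{thm:simple}
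Let $E$ be admissible. There is a separable, nuclear, properly infinite, unital, continuous $C(X)$-algebra $A$ with simple fibres and with the following properties.
\begin{enumerate}
\item Let $p\in M_r(E)$ be a projection and let $\ep>0$. There are a $C(X)$-linear ucp map $\psi\colon E\to A$ and a projection $p'\in M_r(A)$ with $\|p'-\psi(p)\|<\ep$ such that, for every $d$, if $p'\otimes1_d$ is properly infinite, then so is $p\otimes1_d$.
\item If $\cU(E)/\cU^0(E)\to K_1(E)$ has infinite kernel, then so does $\cU(A)/\cU^0(A)\to K_1(A)$.
\item If $X$ is a point and the inclusion $Q\to E$ is a $KK$-equivalence, then $A\otimes\cO_\infty\cong Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The construction.} Fix a dense sequence $(a_i)$ in $E$. We choose inductively finite sets $F_n\subseteq E$, numbers $\ep_n>0$ and indices $k(n)$. Write $\varphi_n=\Phi^0_{k(n)}$ and $\varphi_{m,n}=\varphi_{m-1}\circ\dots\circ\varphi_n$, with $\varphi_{n,n}=\id_E$. We require:
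\begin{itemize}
\item[(1)] $F_{n+1}\supseteq F_n\cup\varphi_n(F_n)$, $\varphi_{n,j}(a_i)\in F_n$ for $i,j\le n$, and $\ep_{n+1}\le\ep_n/2$.
\item[(2)] $\Phi^s_{k(n)}$ is $\ep_n$-multiplicative on $F_n$ for all $s$.
\item[(3)] Let $x\in X$, and let $\chi$ be a ucp map from $E$ to a non-zero \Cs{} with $\chi(h)=h(x)1$ for $h\in C(X)$. If $\chi$ is $2\ep_{n+1}$-multiplicative on $F_{n+1}$, then $\|\chi(\varphi_n(a))\|\ge\|a_x\|-1/n$ for all $a\in F_n$.
\end{itemize}
Given $F_n$ and $\ep_n$, condition (2) holds for all large $k(n)$. We claim that (3) then holds when $F_{n+1}$ is large enough and $\ep_{n+1}$ is small enough. Otherwise there are $a\in F_n$, a convergent sequence $x_l\to x$, and asymptotically multiplicative ucp maps $\chi_l\colon E\to B_l$ with $\chi_l(h)=h(x_l)1$ and $\|\chi_l(\varphi_n(a))\|<\|a_{x_l}\|-1/n$. They induce a unital \sh{} $\chi\colon E\to\prod B_l/\bigoplus B_l$ with $\chi(h)=h(x)1$ and
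$$\|\chi(\varphi_n(a))\|\le\|a_x\|-1/n.$$
The algebra $\chi(E)/\chi(J)$ is a quotient of the fibre $Q$ of $C(X,Q)$ at $x$. It is non-zero by (a), so it equals $Q$. Hence
$$\|\chi(\varphi_n(a))\|\ge\|q(\varphi_n(a))(x)\|=\|\beta(a)(x)\|=\|a_x\|,$$
a contradiction.

Each $\varphi_n$ is completely isometric because $q\varphi_n=\beta$. So $\psi_n(a)=(\varphi_{m,n}(a))_m$ defines unital, $C(X)$-linear complete isometries $\psi_n\colon E\to E_\infty$ with $\psi_n=\psi_{n+1}\varphi_n$. Concatenating the paths $s\mapsto\Phi^s_{k(l)}\varphi_{l,n}$, for $n\le l<m$, and using (1) and (2), we find:
\begin{itemize}
\item[$(*)$] $\varphi_{m,n}$ is joined to $\id_E$ by a point-norm continuous path of ucp maps, all of which are $2\ep_n$-multiplicative on $F_n$.
\end{itemize}
In particular $\psi_n$ is $2\ep_n$-multiplicative on $F_n$. By (1), the closure $A$ of $\bigcup_n\psi_n(E)$ is therefore a separable unital $C(X)$-subalgebra of $E_\infty$. The maps $\psi_n\colon E\to A$ are asymptotically multiplicative and $E$ is properly infinite, so $A$ is properly infinite.

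If $E\xrightarrow{\alpha}M_l\xrightarrow{\alpha'}E$ are ucp maps, then $\alpha\psi_n^{-1}$ extends from $\psi_n(E)$ to a ucp map on $A$ by Arveson's theorem. Composing with $\psi_n\alpha'$, we see that $A$ inherits the completely positive approximation property from $E$. So $A$ is nuclear. By \eqref{eq:norm} we have $\|\psi_n(a)_x\|=\|a_x\|=\|\beta(a)(x)\|$, so $A$ is continuous.

Let $\pi$ be a non-zero quotient map of $A$ that factors through $A_x$, and let $c=\psi_j(a_i)$. For $n\ge i,j$ apply (3) to $\chi=\pi\psi_{n+1}$ and $a=\varphi_{n,j}(a_i)$. This gives $\|\pi(c)\|\ge\|c_x\|-1/n$. As such elements $c$ are dense, $\pi$ is isometric on $A_x$. So $A_x$ is simple.

(i). For large $n$, all the maps in $(*)$ send $p$ to a self-adjoint element within $\min\{\ep,1/4\}/2$ of a projection. By functional calculus, the spectral projections $p_m=1_{[1/2,\infty)}(\varphi_{m,n}(p))$ are all homotopic to $p$. Put $\psi=\psi_n$ and $p'=1_{[1/2,\infty)}(\psi_n(p))$, so that $p'$ is represented by $(p_m)_m$. If $p'\otimes1_d$ is properly infinite, then so is $p_m\otimes1_d$ for large $m$, because the relations $v_i^*v_j=\delta_{ij}1$ are stable. Hence so is $p\otimes1_d$.

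(ii). Let $u_1,\dots,u_l\in\cU(E)$ be pairwise non-homotopic with trivial $K_1$-classes. Choose paths of unitaries from $u_i\oplus1$ to $1$ in some $M_r(E)$. For large $n$, the map $\psi_n$ takes these to paths of invertibles, so each $\psi_n(u_i)$ is invertible with trivial class in $K_1(A)$. Also, by $(*)$, $\varphi_{m,n}(u_i)$ is homotopic to $u_i$ in $\mathrm{GL}(E)$ for all $m\ge n$. If $\psi_n(u_i)$ and $\psi_n(u_j)$ are homotopic in $\mathrm{GL}(A)$, they differ by a finite product of exponentials. Then $\varphi_{m,n}(u_i)$ and $\varphi_{m,n}(u_j)$ are homotopic for large $m$, so $i=j$. Now take unitary parts, and note that $l$ is arbitrary.

(iii). Here we put one more condition on $k(n)$. Let a prime denote the tensor product with $\cO_\infty$ or with its identity map. The sequence $((\Phi_k^0)')_k$ and the map $\beta'$ define two unital \sh s $E'\to(E')_\infty$. The first is homotopic to the constant embedding by Lemma~\ref{lm:lift}. The second has the same $KK$-class as the constant embedding, because $[\beta]=[q]=[\id_E]$ in $KK(E,E)$.

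Both are full. Indeed, by (a) and simplicity of $Q$, the ideal $J$ contains every proper ideal of $E$, so $J'$ contains every proper ideal of $E'$. Let $a\in E'$ be positive of norm one, and let $b$ be $(\Phi^0_k)'(a)$ or $\beta'(a)$. Then $b$ has norm one modulo $J'$, so $(b-1/2)_+$ is full in $E'$. As $E'$ is purely infinite, \cite{KR}, there is $y\in E'$ with $y^*(b-1/2)_+y=1$. So $v=(b-1/2)_+^{1/2}y$ is an isometry with $v^*bv\ge1/2$. This holds for every $k$, which proves fullness.

By Theorem~\ref{thm:KP}, for any finite set $G_n\subseteq E'$ and all large $k(n)$ there is a unitary $v_n\in E'$ such that $\varphi_n'$ and $\theta_n=v_n\beta'(\cdot)v_n^*$ agree within $2^{-n}$ on $G_n$. We let $G_n$ consist of the images of the first $n$ terms of a dense sequence in $E'$ under the compositions $\varphi'_{n,j}$ and $\theta_{n,j}$, for $j\le n$. A telescoping sum then shows that the systems $(\varphi_n')$ and $(\theta_n)$ generate the same subalgebra of $(E')_\infty$. For the first system this is the image of the simple algebra $A\otimes\cO_\infty$. Hence
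$$A\otimes\cO_\infty\cong\varinjlim(E',\theta_n)\cong\varinjlim(E',\beta')\cong\varinjlim(Q',\beta'|_{Q'}).$$
The endomorphism $\beta'|_{Q'}$ is homotopic to the identity, so it is approximately inner by Theorem~\ref{thm:KP}. By Elliott's intertwining argument, \cite[Section 2.3]{Ror2}, the last limit is isomorphic to $Q'\cong Q$.
\end{proof}

\section{Two examples}\label{sec:examples}

Both examples are built from isometric dilations of pairs of matrices, \cite{Po}. Let $\cF$ be the full Fock space over $\C^2$, with vacuum vector $\eta_0$ and creation operators $\lambda_1,\lambda_2$. Let $\cF_R$ be the span of the words of length at most $R$. Put $K=\C^n$, and let $\iota_1,\iota_2\colon K\to K^2$ be the two inclusions. For a contraction $y\colon K\to K^2$ put
$$\delta_y=(1-yy^*)^{1/2},\qquad N_y=\delta_y(K^2),\qquad \cH_y=K\oplus(\cF\otimes N_y).$$
Define operators $T_1,T_2$ on $K\oplus(\cF\otimes K^2)$ by
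$$T_i(\xi,\eta)=\big(y^*\iota_i\xi,\ \eta_0\otimes\delta_y\iota_i\xi+(\lambda_i\otimes1)\eta\big).$$
They are isometries with orthogonal ranges. Their adjoints are given by
$$T_i^*\xi=\iota_i^*y\xi,\qquad T_i^*(\eta_0\otimes\zeta)=\iota_i^*\delta_y\zeta,\qquad T_i^*=\lambda_i^*\otimes1\ \text{ on }\eta_0^\perp\otimes K^2.$$
So $\cH_y$ reduces $T_1$ and $T_2$. If $y$ is an isometry, then $\delta_y$ is the projection onto $(yK)^\perp$, and $T_1T_1^*+T_2T_2^*=1$ on $\cH_y$.

A \emph{model} consists of $n$, a contraction $y$, and lines $L_1,\dots,L_d$ in $K$. Given a set of models, let $s_1,s_2$ and $e_1,\dots,e_d$ be the direct sums, over this set, of the operators $T_1,T_2$ and of the rank one projections $P_{L_1},\dots,P_{L_d}$ on $\cH_y$. Put
$$\cD=C^*(s_1,s_2,e_1,\dots,e_d),$$
and let $I$ be the ideal generated by $e_1,\dots,e_d$. Each $e_i\cD e_i$ is commutative, so $I$ is of type I. Each model gives a representation $\pi$ of $\cD$ on $\cH_y$. Let $\Pi_R$ be the projection onto $K\oplus(\cF_R\otimes K^2)$; it leaves $\cH_y$ invariant.

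\begin{lemma}\label{lm:truncate}
For fixed $n$, $\xi\in K$ and $b\in\cD$, the vector $\pi(b)\xi\in K\oplus(\cF\otimes K^2)$ depends continuously on the model. Moreover, $\|(1-\Pi_R)\pi(b)|_K\|\to0$ as $R\to\infty$, uniformly over all models (for all $n$) and over $b$ in any compact subset of $\cD$.
\end{lemma}

\begin{proof}
The operators $T_i$, $T_i^*$ and $P_{L_j}$ depend norm continuously on the model and increase word length by at most one. So both claims hold for polynomials in the generators, and these are dense in $\cD$.
\end{proof}

The first example is modelled on Milnor's join construction of classifying spaces, \cite{Mi}. Let $\Delta=\{(x_0,\dots,x_d): x_i\ge0,\ \sum x_i=1\}$, where $d\ge1$, and let $\omega$ generate $H^d(\Delta,\partial\Delta)$. Cohomology is \v Cech cohomology with integer coefficients.

\begin{example}\label{ex1}
Let $X$ be compact and metrizable, and let $f=(f_0,\dots,f_d)\colon X\to\Delta$ be continuous. Use all models with $d$ lines. Fix a unital copy $Q$ of $\cO_\infty$ in $C^*(s_1,s_2)$, and put $D=I+Q$. Define unitaries in $D[d]$ by
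$$r_k(z)=1+(z_k-1)e_k,\qquad u_0=1,\qquad u_k=r_1r_2\cdots r_k.$$
Consider the projection
$$p=\big(\sqrt{f_if_j}\;u_i^*u_j\big)_{i,j=0}^d\in M_{d+1}(C(X,D[d])).$$
Let $E$ be generated by $C(X,Q)$ and the entries of $p$. It is admissible by Lemma~\ref{lm:admissible}.
\end{example}

Fix $n\ge2$, and let $\cR$ be the set of unitaries $1+(z-1)P_L$ on $K$, where $z\in\T$ and $L$ is a line. For $x\in X$ and $r\in\cR^d$, the formulas in Example~\ref{ex1} define a projection $p(x,r)$ on $K^{d+1}$. Put
$$W=\{(x,p(x,r)) : x\in X,\ r\in\cR^d\}.$$
The ranges of these projections form a vector bundle $V$ of rank $n$ over the compact space $W$.

\begin{lemma}\label{lm:euler}
If $f^*\omega\ne0$ in $H^d(X,f^{-1}(\partial\Delta))$, then the Euler class $e(V^{\oplus d})$ is non-zero.
\end{lemma}

\begin{proof}
Put $t=d(2n-1)$. The space $\cR$ is the one-point compactification of the connected oriented manifold $(\T\setminus\{1\})\times P(K)$, which has dimension $2n-1$. So $H^t(\cR^d)\cong\Z$; let $\nu$ be a generator. The part of $W$ over $X^\circ=X\setminus f^{-1}(\partial\Delta)$ is $X^\circ\times\cR^d$.

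Suppose first that $X=\Delta$ and $f=\id$. Fix a unit vector $\xi\in K$. Let $\zeta_i$ be the section of $V$ obtained by applying $p(x,r)$ to the vector with $\sqrt{x_i}\,\xi$ in place $i$ and zero elsewhere. We have $p(x,r)=aa^*$, where $a$ is the isometric column $(\sqrt{x_i}\,u_i^*)_i$. Hence $\zeta_i=a(x_iu_i\xi)$, and
$$\zeta_{k-1}+\zeta_k=a\,u_{k-1}(x_{k-1}\xi+x_kr_k\xi),\qquad k=1,\dots,d.$$
These $d$ sections have exactly one common zero. It is the point where all the $x_i$ are equal and every $r_k$ is $1-2P_{\C\xi}$. The zero is non-degenerate, because $r\mapsto r\xi$ is a local diffeomorphism from $\cR$ to the unit sphere of $K$ at $1-2P_{\C\xi}$, and because the differences $x_{k-1}-x_k$ are coordinates on $\Delta$. So $e(V^{\oplus d})$ is the image of $\pm\omega\times\nu$. By naturality, for general $X$ it is the image of $\pm f^*\omega\times\nu$ under
$$H_c^{d+t}(X^\circ\times\cR^d)\longrightarrow H^{d+t}(W).$$

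We claim that the fibres of $W\to X$ over points outside $X^\circ$ have dimension less than $t$. If $f_0(x)=0$, then $p(x,r)$ does not depend on $r_1$, and if $f_d(x)=0$, it does not depend on $r_d$. If $f_i(x)=0$ with $0<i<d$, it depends on $r_i$ and $r_{i+1}$ only through their product. Such a product differs from $1$ by an operator of rank at most two, and the unitaries with this property form a set of dimension $4n-4<2(2n-1)$. All sets and maps involved are semi-algebraic, so the claim follows.

Thus the Leray spectral sequence of $W\to X$ vanishes above row $t$. The coefficient sheaf of row $t$ is the constant sheaf $\Z$ on $X^\circ$, extended by zero. The resulting edge homomorphism $H^{d+t}(W)\to H^d_c(X^\circ)$ sends the image of $\alpha\times\nu$ to $\pm\alpha$, by naturality of the spectral sequence. So it sends $e(V^{\oplus d})$ to $\pm f^*\omega\ne0$.
\end{proof}

\begin{proposition}\label{prop:ex1}
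In Example~\ref{ex1}, if $f^*\omega\neq0$, then $p\otimes1_d$ is not properly infinite in $M_{d(d+1)}(E)$.
\end{proposition}

\begin{proof}
Suppose that it is. The diagonal entries $f_i$ of $p$ add up to $1$, so $p$ is full. Hence there is a column $v\in E^{d(d+1)}$ with $v^*v=1$ and $(p\otimes1_d)v=v$. By Lemma~\ref{lm:truncate} there is $R$ such that $\Pi_R\pi(v(x,z))\xi\ne0$ for all $x$ and $z$, all models, and all unit vectors $\xi\in K$. Put $m=d(d+1)\dim\cF_R$. Now fix $n\ge m$ and a unit vector $\xi\in K=\C^n$, and let $\mathbb B$ be the closed unit ball of $\Hom(K,K^2)$.

Consider the representation $b\mapsto\pi(b(x,z))$ of $E$ on $\cH_y$. It depends only on $y$ and on the point $(x,p(x,r))\in W$, where $r_k=1+(z_k-1)P_{L_k}$, since this is true on the generators of $E$. So $\Pi_R\pi(v(x,z))\xi$ is a continuous, nowhere vanishing function on $W\times\mathbb B$. The image of $p$ preserves $K^{d+1}$, so the component of this function in $K^{d(d+1)}$ is a section $\sigma$ of $V^{\oplus d}$. The remaining component consists of $m$ vectors in $N_y$. Use these as the first $m$ columns of an operator $w\in\Hom(K,K^2)$ whose other columns are zero. Then $(\sigma,w)$ is a nowhere vanishing section of $V^{\oplus d}\oplus\Hom(K,K^2)$ over $W\times\mathbb B$, and the range of $w$ lies in $N_y$.

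If $\|y\|=1$, there is a unit vector $\zeta$ with $yy^*\zeta=\zeta$. It lies in the range of $y$ and is orthogonal to $N_y$. So $w$ is not a positive multiple of $y$. Consequently $(\sigma,(1-s)w-sy)$ has no zeros on $W\times\partial\mathbb B$ for $0\le s\le1$, and the restriction of $(\sigma,w)$ to $W\times\partial\mathbb B$ is homotopic, without zeros, to $(0,-y)$. The two therefore have the same relative Euler class in $H^*(W\times\mathbb B,W\times\partial\mathbb B)$. For $(\sigma,w)$ this class is zero. For $(0,-y)$ it is the product of $e(V^{\oplus d})$ with the orientation class of $(\mathbb B,\partial\mathbb B)$, which is non-zero by Lemma~\ref{lm:euler}.
\end{proof}

The second example will allow an arbitrary Kirchberg algebra $Q$. For this we need $\cO_2$ to act, so $y$ must be an isometry and the ball $\mathbb B$ is no longer available.

\begin{example}\label{ex2}
Let $d=1$, and use all models in which $y$ is an isometry. Then $C^*(s_1,s_2)\cong\cO_2$. Put $e=e_1$ and $e'=s_2es_2^*$, and define unitaries in $C(\T,\cD)$ by
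$$u(z)=1+(z-1)e,\qquad u'(z)=1+(z-1)e'.$$
\end{example}

We shall separate $u$ from $u'$ by framed bordism. For a virtual real vector bundle $\tau$ over a finite complex $M$, let $\Omega(M;\tau)$ be the zeroth stable homotopy group of the Thom spectrum $M^{-\tau}$. It depends only on the stable spherical fibration of $\tau$. By the Pontryagin--Thom theorem it is the bordism group of maps $g\colon Z\to M$ from closed manifolds, equipped with a stable isomorphism $TZ\cong g^*\tau$. If $M$ is a closed manifold, Atiyah duality, \cite{At}, identifies $\Omega(M;TM\oplus\tau)$ with the stable cohomotopy group $\pi^0(M^\tau)$.

Let $S$ be a Hermitian vector bundle of rank $m$ over a closed manifold $B$, and let $\ad S$ be its bundle of skew-Hermitian endomorphisms. Let $\varpi\colon\Fr\to B$ be the bundle of unitary maps $S_b\to\C^m$. Its vertical tangent bundle is $\varpi^*\ad S$. So there is a Gysin map
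$$\varpi_!\colon\pi^0(\Fr_+)=\Omega(\Fr;T\Fr)\longrightarrow\Omega(B;TB\oplus\ad S)=\pi^0(B^{\ad S}).$$

\begin{lemma}\label{lm:segal}
For all $m,k\ge1$ one can choose $B$ and $S$ such that $k\,\varpi_!(\epsilon)\ne0$ for every unit $\epsilon$ of the ring $\pi^0(\Fr_+)$.
\end{lemma}

\begin{proof}
Take a prime $\ell>\max\{m,k\}$, and let $G=(\Z/\ell)^m\subseteq\T^m\subseteq U(m)$. Put $\widetilde B_r=(S^{2r+1})^m$ and $B_r=\widetilde B_r/G$, so that $BG=\bigcup_rB_r$. The finite group $\pi_m^s(BG_+)$ is the bordism group of free $G$-manifolds $Z$ of dimension $m$ with a stable framing of $Z/G$. Sending $Z$ to $\widetilde B_r\times_GZ\to B_r$ defines homomorphisms
$$\Nm_r\colon\pi^s_m(BG_+)\to\Omega(B_r;TB_r\oplus\R^m)=\pi^{-m}(B_{r+}).$$
Now $\pi_m^s(BG_+)$ is a direct summand of the equivariant stable stem $\pi_m^G$, \cite{tD}. By the Segal conjecture, proved in \cite{AGM,Car}, the natural map $\pi_m^G\to\pi^{-m}(BG_+)$ is an isomorphism after $\ell$-completion. The maps $\Nm_r$ are its restrictions. The groups $\pi^{-j}(B_{r+})$ are finite for $j\ge1$, so $\pi^{-m}(BG_+)=\varprojlim_r\pi^{-m}(B_{r+})$. Hence there is $r_0$ such that the kernel of $\Nm_{r_0}$ has order prime to $\ell$.

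Choose $r\geq r_0$ with $2r\ge\dim B_{r_0}+m^2$. Put $B=B_r$ and $S=\widetilde B_r\times_G\C^m$. Then $\Fr=\widetilde B_r\times_GU(m)$. Let $\Fr_0$ be the part of $\Fr$ over $B_{r_0}$, and let $M=U(m)/G$. The bundle $\Fr\to M$ has $2r$-connected fibre $\widetilde B_r$. So it has a section, and the inclusion $\Fr_0\to\Fr$ is homotopic to the projection $\Fr_0\to M$ followed by this section. Therefore the restriction of $\epsilon$ to $\Fr_0$ is pulled back from a unit $\epsilon_0\in\pi^0(M_+)$.

Write the adjoint representation of $U(m)$ as $\R^m\oplus\mathfrak n$, where $\R^m$ is the Lie algebra of $\T^m$. We also write $\mathfrak n$ for the associated bundles. Then $\ad S=\R^m\oplus\mathfrak n$ and $TM=\R^m\oplus\mathfrak n$. Restrict $\varpi_!(\epsilon)$ along $\Sigma^mB_{r_0+}\subseteq B^{\ad S}$. This replaces $\Fr$ by $\Fr_0$ and multiplies $\epsilon$ by the stable cohomotopy Euler class $\gamma(\mathfrak n)$. On $\Fr_0$ this product is pulled back from $\epsilon_0\gamma(\mathfrak n)$ on $M$. Let $Z/G\to M$ be a stably framed $m$-manifold dual to $\epsilon_0\gamma(\mathfrak n)$, and let $\alpha\in\pi^s_m(BG_+)$ be the class of $Z$. The pull-back of $Z/G$ to $\Fr_0$ is $\widetilde B_{r_0}\times_GZ$. So the restriction of $\varpi_!(\epsilon)$ is $\Nm_{r_0}(\alpha)$.

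The Hurewicz image of $\alpha$ is the image of $\pm e(\mathfrak n)\cap[M]$ in the homology of $BG$. The manifold $M$ fibres over the flag manifold $U(m)/\T^m$ with fibre $\T^m/G$, and $\mathfrak n$ is pulled back from the tangent bundle of the flag manifold, whose Euler characteristic is $m!$. So $e(\mathfrak n)\cap[M]=\pm m!\,[\T^m/G]$. The map $\T^m/G\to BG$ is a product of $m$ loops, each generating $\pi_1(B\Z/\ell)$, so it represents a non-zero class in $H_m(BG;\Z/\ell)$. As $\ell$ does not divide $k\,m!$, the element $k\alpha$ has non-zero image in this group. Its order is thus divisible by $\ell$, whence $k\,\Nm_{r_0}(\alpha)\ne0$.
\end{proof}

\begin{proposition}\label{prop:ex2}
In Example~\ref{ex2}, the unitaries $u^k$ and $u'^{\,k}$ are not homotopic in $\cU(C(\T,\cD))$ for any $k\ge1$.
\end{proposition}

\begin{proof}
Suppose that $(w_t)$ is a path of unitaries from $1$ to $u^ku'^{\,-k}$. By Lemma~\ref{lm:truncate} there is $R$ such that $\Pi_R\pi(w_t(z))\xi\ne0$ for all $t$ and $z$, all models, and all unit vectors $\xi\in K$. Put $m=\dim\cF_R$, take $B$ and $S$ from Lemma~\ref{lm:segal}, and put $\tau=TB\oplus\ad S$. Fix $l$ with $2l>\dim B+m^2$.

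The group $J(\C P^l\times B)$, of vector bundles modulo stable fibre homotopy equivalence of their sphere bundles and modulo trivial bundles, is finite, \cite{At}. Let $n>\max\{l,m\}$ be a multiple of its order, so large that $S$ embeds into the trivial bundle with fibre $K\ominus\C\xi$. Here $\xi$ is a fixed unit vector in $K=\C^n$.

Let $Y$ be the closed manifold of pairs $(b,j)$, where $b\in B$ and $j\colon S_b\to S_b\oplus K$ is an isometry. To such a pair associate the isometry $y\colon K\to K^2$ that equals $j$ on $S_b$ and $\iota_1$ on $S_b^\perp$. The spaces $N_y=(S_b\oplus K)\ominus jS_b$ form a vector bundle $N$ over $Y$, and $N\oplus S\cong K\oplus S$. Since $y\xi=\iota_1\xi$, we have $T_2^*\xi=0$, so $\pi(u'(z))\xi=\xi$.

Put $\cM=[0,1]\times\T\times P(K)\times Y$, and write $\xi'(z,L)=\xi+(z^k-1)P_L\xi$. Then $\Pi_R\pi(w_t(z))\xi$ is a nowhere vanishing section of $K\oplus N^{\oplus m}$ over $\cM$. It equals $(\xi,0)$ at $t=0$ and $(\xi',0)$ at $t=1$. We compare it with the section
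$$\sigma=\big((1-t)\xi+t\xi',\ t(1-t)(1-jj^*)|_{\C^m}\big),$$
where $\C^m$ is a fixed subspace of the summand $K$ of $S_b\oplus K$, and $N^{\oplus m}=\Hom(\C^m,N)$. The two sections agree on $\partial\cM$.

The section $\sigma$ vanishes exactly when $t=1/2$, $z^k=-1$, $L=\C\xi$ and $jS_b=\C^m$. The first component has non-degenerate zeros in $(t,z,L)$. At a zero of the second, the derivative of $(1-jj^*)|_{\C^m}$ in the direction $a\in\Hom(S_b,N)$ is $-aj^*|_{\C^m}$. So $\sigma$ is transverse to the zero section, and its zero set $Z$ consists of $k$ copies of $\Fr$. These are permuted by the rotations of $\T$ that preserve $\sigma$. Since the other section has no zeros, $[Z]=0$ in $\Omega(\cM;T\cM-K-N^{\oplus m})$.

Let $L$ also denote the tautological line bundle over $P(K)$. We have $\R^2\oplus TP(K)\cong\Hom(L,K)$ and $TY\cong\tau\oplus\Hom(S,N)$, and $N$ is stably isomorphic to $K$. So $T\cM-K-N^{\oplus m}$ is stably isomorphic to the pull-back of the virtual bundle
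$$\tau'=\tau+n\,(L^*\oplus S^*-\C^{m+1})$$
over $P(K)\times B$, by an isomorphism invariant under rotations of $\T$. Thus $[Z]=0$ in $\Omega(P(K)\times B;\tau')$, and the $k$ copies of $\Fr$ represent the same class in this group.

A null-bordism of $Z$ has dimension $\dim B+m^2+1\le2l$. So it can be deformed, relative to $Z$, into $\C P^l\times B$, where $\C\xi\in\C P^l\subseteq P(K)$. There, by the choice of $n$, the spherical fibrations of $\tau'$ and $\tau$ are stably equivalent. We obtain a homomorphism
$$\Omega(\C P^l\times B;\tau')\to\Omega(B;\tau).$$
It sends the class of each copy of $\Fr$ to the class given by $\varpi\colon\Fr\to B$ and some stable equivalence between the spherical fibrations of $T\Fr$ and $\varpi^*\tau$. Such an equivalence differs from the canonical one by a unit $\epsilon\in\pi^0(\Fr_+)$. Hence $k\,\varpi_!(\epsilon)=0$, contrary to Lemma~\ref{lm:segal}.
\end{proof}

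\section{$K_1$-injectivity of simple infinite \Cs s}

We now combine the examples with Theorem~\ref{thm:simple}.

\begin{theorem}\label{thm:main1}
Let $Q$ be a unital Kirchberg algebra. There is a simple, separable, nuclear, properly infinite unital \Cs{} $A$ such that $A\otimes\cO_\infty\cong Q$ and such that the map $\cU(A)/\cU^0(A)\to K_1(A)$ has infinite kernel.
\end{theorem}

\begin{proof}
Take $\cD$ and $I$ from Example~\ref{ex2}, and embed $Q$ unitally into $C^*(s_1,s_2)\cong\cO_2$. Put
$$I_0=\{g\in C([0,1],M_2(I)) : g(0)=0,\ g(1)\in I\oplus0\}.$$
This algebra is of type I. It is the mapping cone of the $KK$-equivalence $I\to M_2(I)$, so it is $KK$-equivalent to zero. Let $D=I_0+Q\subseteq C([0,1],M_2(\cD))$, where $Q$ is embedded as constant diagonal matrices. The algebra $E=D[1]$ is admissible by Lemma~\ref{lm:admissible}, with $X$ a point. Its ideal $J=C_0(\T\setminus\{1\},I_0)$ is $KK$-equivalent to zero, so $Q\to E$ is a $KK$-equivalence. Evaluating at $1\in[0,1]$ and taking the upper left entry gives a unital \sh{} $\rho\colon E\to C(\T,\cD)$.

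The projections $e$ and $e'$ are equivalent in $I$. So there is a path $(p_s)$ of projections in $M_2(I)$ from $e\oplus0$ to $e'\oplus0$. For $k\ge0$ put
$$w_k(z)(s)=\big(1+(z^k-1)p_0\big)\big(1+(z^k-1)p_s\big)^*.$$
Then $w_k$ is a unitary in $1+J$, so $[w_k]=0$ in $K_1(E)$, and $\rho(w_k)=u^ku'^{\,-k}$. If $w_k$ and $w_l$ were homotopic with $k>l$, then $u^{k-l}$ and $u'^{\,k-l}$ would be homotopic, contrary to Proposition~\ref{prop:ex2}. So $\cU(E)/\cU^0(E)\to K_1(E)$ has infinite kernel. Now apply Theorem~\ref{thm:simple}.
\end{proof}

The algebra $A$ is $KK$-equivalent to $Q$ by an equivalence that preserves the class of the unit. In particular, every triple $(K_0,[1],K_1)$ of countable abelian groups with a distinguished element occurs for an example that satisfies the Universal Coefficient Theorem. For $Q=\cO_2$ the algebra $A$ has trivial $K$-theory and hence contains $\cO_2$ unitally. Then $M_n(A)\cong A$ for all $n$, so no matrix algebra over $A$ is $K_1$-injective.

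\begin{corollary}\label{cor:free}
Let $B_1$ and $B_2$ be separable, exact, properly infinite unital \Cs s. Then the full unital free product $B_1*B_2$ is not $K_1$-injective.
\end{corollary}

\begin{proof}
Let $A\supseteq\cO_2$ be as above, and take $w\in\cU(A)\setminus\cU^0(A)$. Embed $B_1$ and $B_2$ unitally into $\cO_2$. Choose projections $p_i\in B_i$ with $p_i\sim1\precsim1-p_i$. If $B_1*B_2$ were $K_1$-injective, then $p_1$ and $p_2$ would be homotopic in $B_1*B_2$, by \cite[Proposition 5.1]{BRR}. Apply the \sh{} $B_1*B_2\to A$ given by the inclusion on $B_1$ and by $w(\cdot)w^*$ on $B_2$. It shows that $p_1$ is homotopic to $wp_2w^*$ in $A$. Also $p_1$ and $p_2$ are homotopic in $\cO_2$. So $w$ is homotopic to a unitary that commutes with $p_2$. As $K_1(A)=0$, \cite[Lemma 2.4(ii)]{BRR} gives $w\in\cU^0(A)$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main2}
Let $X$ be a compact metrizable space of finite covering dimension $d\ge1$.
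\begin{enumerate}
\item $M_{d+1}(\cB)$ is properly infinite for every unital $C(X)$-algebra $\cB$ with properly infinite fibres.
\item There is a separable, nuclear, unital, continuous $C(X)$-algebra $\cB$, all of whose fibres are simple and properly infinite, such that $M_d(\cB)$ is not properly infinite. If $X$ is connected, then $M_d(\cB)$ is finite.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is Proposition~\ref{prop:upper}. For (ii), since $\dim X=d$, some map from a closed subset of $X$ to $\partial\Delta$ does not extend to a map $X\to\partial\Delta$. Extend it to $f\colon X\to\Delta$. Then $f^*\omega\ne0$ by Hopf's extension theorem; see \cite[Chapters VI and VIII]{HW}.

Let $E$ and $p$ be as in Example~\ref{ex1}. Take $A$, $\psi$ and $p'$ from Theorem~\ref{thm:simple}(i), with $\ep=1/(d+1)$, and put
$$\cB=p'M_{d+1}(A)p'.$$
This is a separable, nuclear, continuous $C(X)$-algebra. By Proposition~\ref{prop:ex1}, $M_d(\cB)$ is not properly infinite.

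The diagonal entries of $\psi(p)$ are $f_0,\dots,f_d$, because $\psi$ is unital and $C(X)$-linear. For each $x$ there is $i$ with $f_i(x)\ge1/(d+1)$, and then the entry $p'_{ii}$ is invertible in $A_x$. So $1_{A_x}\precsim p'_x$. Hence $\cB_x$ is properly infinite, and it is simple because $A_x$ is.

Suppose that $X$ is connected and that $v\in M_d(\cB)$ is a non-unitary isometry. The continuous function $x\mapsto\|(1-vv^*)_x\|$ takes values in $\{0,1\}$, so it is identically $1$. As the fibres are simple, $1-vv^*$ is full. So $1\precsim(1-vv^*)\otimes1_l\sim1-v^lv^{*l}$ for some $l$. Then $M_d(\cB)$ is properly infinite, a contradiction.
\end{proof}

\begin{corollary}\label{cor:pullback}
There is a finite unital \Cs{} which is the pull-back of two separable, nuclear, properly infinite unital \Cs s along surjections onto a simple \Cs.
\end{corollary}

\begin{proof}
Take $X=[0,1]$ and $f(x)=(1-x,x)$ in the proof above. Then $\cB$ is finite, and it is the pull-back of $\cB_{[0,1/2]}$ and $\cB_{[1/2,1]}$ over $\cB_{1/2}$. The entry $p'_{00}$ is invertible over $[0,1/2]$, and $p'_{11}$ is invertible over $[1/2,1]$. So both algebras are properly infinite.
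\end{proof}

\section{Concluding remarks}

By \cite[Proposition 2.7]{BRR}, the algebra $\cB_{1/2}$ in Corollary~\ref{cor:pullback} is not $K_1$-injective. So the existence of a simple, nuclear, infinite counterexample does not depend on Example~\ref{ex2}. The Segal conjecture enters only through Theorem~\ref{thm:main1}, where it allows us to reach every Kirchberg algebra.

The proof of Theorem~\ref{thm:main2}(ii) uses only that there is a map $f\colon X\to\Delta$ with $f^*\omega\ne0$. By Tietze's theorem such a map exists as soon as $X$ has a closed subset of dimension exactly $d$. Thus no single matrix size works over the Hilbert cube. We also obtain a converse to \cite[Proposition 6.4]{BRR}.

\begin{proposition}
Let $X$ be a compact metrizable space. Every unital $C(X)$-algebra with properly infinite fibres is properly infinite if and only if $X$ is totally disconnected.
\end{proposition}

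\begin{proof}
The ``if'' part is Proposition~\ref{prop:upper} with $d=0$. If $X$ is not totally disconnected, choose $f\colon X\to[0,1]$ taking the values $0$ and $1$ at two points of one connected component. Then $f^{-1}(0)$ and $f^{-1}(1)$ are not separated by a clopen set, which means that $f^*\omega\ne0$. Now argue as in Theorem~\ref{thm:main2}(ii) with $d=1$.
\end{proof}

Two questions are not settled by our arguments. The first arises because an infinite dimensional compact space need not contain closed subsets of large finite dimension.

\begin{question}
Let $X$ be any infinite dimensional compact metrizable space, and let $d\ge2$. Is there a unital $C(X)$-algebra $\cB$ with properly infinite fibres such that $M_d(\cB)$ is not properly infinite?
\end{question}

The second is suggested by \cite[Remark 6.3]{BRR}. We do not know if the fibres in Theorem~\ref{thm:main2}(ii) are mutually isomorphic.

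\begin{question}
For $d\geq2$, can the algebra $\cB$ in Theorem~\ref{thm:main2}(ii) be taken to be a corner of $C(X,D)$ for a simple nuclear \Cs{} $D$, at least when $X=\T^d$?
\end{question}

\end{document}
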